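\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nef}{Nef}
\newcommand{\NE}{\overline{\rm NE}}
\newcommand{\R}{\mathbb R}

\title{MORI'S THEOREM WITHOUT PROJECTIVITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newtheorem{warning}{Warning}

\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem*{lemma}{Lemma}
\newtheorem*{barrier}{Barrier}
\newtheorem*{theorem}{Theorem}

\begin{document}

\maketitle

A failure of positivity is known to produce rational curves
in the following cases:
\begin{description}
\item{(1)}
if the canonical divisor $K$ of a smooth projective variety
is not nef, then $K\cdot C<0$ for some rational curve $C$
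(Mori \cite{Mo});
\item{(2)}
the same holds for $K+B$ on projective Kawamata log terminal
pairs \cite{Ka} and log canonical pairs \cite{Fu11};
\item{(3)}
a nonprojective smooth Moishezon $3$-fold contains a rational
curve (Peternell \cite{Pe}; see also \cite[Chapter~5]{Ko});
\item{(4)}
in any dimension, a nonprojective Moishezon manifold contains
a rational curve $C$ with $-[C]$ in the closed cone of curves
(Villalobos-Paz \cite{VP}; cf.\ the earlier criterion in
\cite{Sh97});
\item{(5)}
Mori's theorem holds for compact K\"ahler manifolds and for
Kawamata log terminal K\"ahler pairs
\cite{CH} \cite{Ou} \cite{HP} (see also \cite{LSWZ}); and
\item{(6)}
the analogue of (4) holds in Fujiki's class $\mathcal C$
\cite{HLX}, where moreover a nef and big canonical class
is K\"ahler if it is positive on rational curves
\cite[Theorem~1.7]{HX}.
\end{description}
In (1), (2) and (5) the space carries an ample or K\"ahler class.
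In (3), (4) and (6) it need not, but those results do not
turn the failure of nefness of $K$ into a rational curve of
negative degree.
In 1995 Bonavero recorded the following as an open question
\cite[\S3.2.1.2]{Bo95}:
{\em if the canonical bundle of a Moishezon manifold is not nef,
is there a rational curve $C$ with $K\cdot C<0$?\/}
As far as we know, it has remained open.

We prove that the answer is yes in every dimension.
The same conclusion holds for log canonical pairs on arbitrary
proper algebraic spaces, also over a base, and on compact spaces
in Fujiki's class $\mathcal C$.
A cone theorem for proper algebraic spaces follows.
We do not bound the degree of $C$ (see Question~\ref{qlen}),
but part (ii) of the theorem recovers the usual consequence
of such a bound for adjoint divisors.
The notation is collected at the end.

We work over $\mathbb C$, with a space $X$ of dimension $n$
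of one of two kinds:
\begin{description}
\item{\rm (ALG)}
$X$ is a normal integral algebraic space, proper over
a quasi-projective variety $S$; a {\em class\/} is an element
of $N^1(X/S)$, and ampleness and nefness are meant over $S$; or
\item{\rm (FUJ)}
$X$ is a normal irreducible compact complex space, bimeromorphic
to a compact K\"ahler manifold, and $S$ is a point;
a {\em class\/} is an element of $H^{1,1}_{\rm BC}(X,\R)$,
{\em ample\/} means K\"ahler, and {\em birational\/} means
bimeromorphic.
\end{description}
For $S$ a point, the spaces in (ALG) are the normal Moishezon
spaces \cite{Ar}.
A {\em curve\/} is irreducible and compact, and it lies over a
point of $S$.
A {\em model\/} of $X$ is a proper birational morphism
$\pi:Y\to X$ with $Y$ smooth and projective over $S$,
respectively with $Y$ a compact K\"ahler manifold.
Models exist by Chow's lemma and resolution of singularities.
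In (ALG) a class is nef if and only if its pull-back to a model
is nef.
In (FUJ) we take this as the definition.
By \cite{Pa} it is independent of the model, and it agrees with
the metric definition when $X$ is smooth.

\begin{definition}
A class $L$ on $X$ is {\em adjoint\/} if, on some model
$\pi:Y\to X$,
$$
\pi^*L\equiv K_Y+\Gamma+M,
$$
where
\begin{itemize}
\item
$\Gamma$ is an $\R$-divisor with simple normal crossing support
and with coefficients $\le 1$;
\item
every component of $\Gamma$ with a negative coefficient is
$\pi$-exceptional; and
\item
$M$ is a nef class on $Y$.
\end{itemize}
\end{definition}

Thus $K_X+B$ is adjoint for a log canonical pair $(X,B)$ with an
$\R$-boundary $B$, and so is the log canonical class of a
generalized log canonical pair.
The sum of an adjoint class and a nef class is adjoint.
The three conditions persist on any model $\nu:Y_1\to Y$ that is
a log resolution of $(Y,\Gamma)$, if we replace $M$ by $\nu^*M$
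and $\Gamma$ by the divisor $\Gamma_1$ with
$K_{Y_1}+\Gamma_1=\nu^*(K_Y+\Gamma)$.

The proof rests on three known results, which we state for both
settings at once.
In (ALG) they are published theorems.
In (FUJ) we depend on the recent preprints \cite{HX} and
\cite{Fu26}, and later on \cite{Ou}.
\begin{description}
\item{\rm (NEG)}
Let $g$ be a proper birational morphism of normal spaces, and
let $\Theta$ be an $\R$-Cartier divisor on its source.
If $\Theta\cdot C\le0$ for all curves $C$ contracted by $g$, and
$g_*\Theta\ge0$, then $\Theta\ge0$
\cite[Lemma~3.39]{KM} \cite[Lemma~1.3]{Wa}.
For algebraic spaces, apply this on an \'etale chart of the target.
\item{\rm (RCC)}
If $V$ is a variety, or a compact complex space, with Kawamata
log terminal singularities, then every fibre of a resolution
$W\to V$ is rationally chain connected
\cite[Corollary~1.5]{HM} \cite[Corollary~1.2]{Fu26}.
\item{\rm (MMP)}
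Let $Y$ be a model.
Let $D$ be the sum of $K_Y$, of an $\R$-divisor $\Delta$ with
simple normal crossing support and coefficients in $[0,1)$, and
of an ample class.
Then there is a finite chain of $D$-flips and $D$-negative
divisorial contractions
$$
Y=Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_m
$$
that ends with a minimal model or a Mori fibration
\cite[Corollary~1.4.2]{BCHM} \cite[Theorem~1.5]{HX}.
\end{description}
Let us spell out (MMP).
Each $Y_i$ is projective over $S$, respectively compact K\"ahler,
and has Kawamata log terminal singularities.
Write $D_i$ for the transform of $D$ on $Y_i$.
The $i$-th step is a diagram of birational contractions
$$
Y_i\stackrel{f_i}{\longrightarrow}Z_i\longleftarrow Y_{i+1}
$$
in which $-D_i$ is $f_i$-ample and the right arrow is small or
the identity.
At the end, either $D_m$ is nef, or there is a contraction
$f_m:Y_m\to Z_m$ with $\dim Z_m<n$ and with $-D_m$ ample over $Z_m$.

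Given such a chain, we fix a model $W$ with birational morphisms
$p_i:W\to Y_i$ for all $i$.
No step extracts a divisor.
So, comparing the discrepancies on $Y_i$ and $Y_{i+1}$, we get
a $p_{i+1}$-exceptional $\R$-divisor $N_i$ on $W$ such that
\begin{equation}\label{step}
p_i^*D_i\equiv p_{i+1}^*D_{i+1}+N_i .
\end{equation}
We call a curve on $W$ {\em vertical\/} if one of the morphisms
$f_i\circ p_i$ contracts it.
This includes $i=m$ in the case of a Mori fibration.

The next lemma is the monotonicity of discrepancies
\cite[(2.13.3)]{Sh85}, together with the positivity of $-N_i$
on the fibres of the graph of the step; cf.\
\cite[proof of Lemma~5-1-17]{KMM} and
\cite[Lemma and Monotonicity]{Sh02}.
We include the proof in the form that we need.

\begin{lemma}
Let $i<m$, and let $\Phi$ be a fibre of $p_{i+1}$. Then:
\begin{enumerate}
\item
every curve $C\subset\Phi$ is vertical and satisfies
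$N_i\cdot C=p_i^*D_i\cdot C\le0$, with equality exactly when
$p_i(C)$ is a point;
\item
$N_i\ge0$; and
\item
if $\Phi$ meets $\Supp N_i$, then $p_i(\Phi)$ is not a point.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $p_i(\Phi)$ lies in a fibre of $f_i$, and $-D_i$ is
$f_i$-ample.
With \eqref{step} this gives the first statement.
The second then follows from (NEG).

Suppose that $\Phi=p_{i+1}^{-1}(y)$ and that $p_i(\Phi)$ is a point.
The image of $W$ in $Y_i\times Y_{i+1}$ is proper over $Y_{i+1}$,
and its fibre over $y$ is one point.
So it is finite over an open neighbourhood $U$ of $y$.
Hence $p_i$ contracts every curve in a fibre of $p_{i+1}$ over $U$,
and $N_i$ has degree $0$ on all these curves.
Applying (NEG) over $U$ to the exceptional divisors $\pm N_i$,
we get $N_i=0$ on $p_{i+1}^{-1}(U)$.
Thus $\Phi$ misses $\Supp N_i$.
\end{proof}

It is a familiar consequence of (NEG) that a nef class lying
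below $D$ stays below every $D_i$.
Our main tool says that nonnegativity on rational curves is
enough for this.

\begin{barrier}
In the situation of {\rm (MMP)}, suppose that
$D\equiv\Lambda+E$, where $E$ is an effective $\R$-divisor on $Y$
and $\Lambda$ is a class such that
$$
p_0^*\Lambda\cdot C\ge0
\quad\text{for every vertical rational curve } C\subset W.
$$
Then $D_m$ is nef, and
$$
p_m^*D_m\equiv p_0^*\Lambda+G
$$
for an $\R$-divisor $G$ with $0\le G\le p_0^*E$.
\end{barrier}

\begin{proof}
Put $G_i=p_0^*E-N_0-\dots-N_{i-1}$.
By \eqref{step} and the lemma,
\begin{equation}\label{gap}
p_i^*D_i\equiv p_0^*\Lambda+G_i
\qquad\text{and}\qquad G_i\le p_0^*E .
\end{equation}
We first show that all $G_i$ are effective.
This is clear for $i=0$.
Suppose that $G_i$ is effective and $G_{i+1}=G_i-N_i$ is not.
Let
$$
\theta=\min_Q\frac{\mult_Q G_i}{\mult_Q N_i},
$$
where $Q$ runs over the components of $N_i$.
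Then $0\le\theta<1$, and $G'=G_i-\theta N_i$ is effective.
A component $Q$ that attains the minimum is not a component of $G'$.
So there is a point
$$
x\in\Supp N_i\setminus\Supp G'.
$$
By \eqref{step} and \eqref{gap},
$$
p_0^*\Lambda\equiv(1-\theta)\,p_i^*D_i+\theta\,p_{i+1}^*D_{i+1}-G'.
$$
Let $\Phi$ be the fibre of $p_{i+1}$ through $x$.
For a rational curve $C\subset\Phi$ the hypothesis gives
\begin{equation}\label{signs}
0\le p_0^*\Lambda\cdot C=(1-\theta)\,p_i^*D_i\cdot C-G'\cdot C .
\end{equation}
The first term on the right is $\le0$ by the lemma.
If $C\not\subset\Supp G'$, then also $-G'\cdot C\le0$, and so both
terms vanish.
Since $\theta<1$, we have proved:
\begin{quote}
a rational curve $C\subset\Phi$ that has a point outside
$\Supp G'$ is disjoint from $\Supp G'$ and is contracted by $p_i$.
\end{quote}
By (RCC), any point of $\Phi$ is joined to $x$ by a chain of
rational curves in $\Phi$.
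The first curve contains $x$, so it misses $\Supp G'$ and is
contracted by $p_i$.
The second curve meets the first, so it too has a point outside
$\Supp G'$, and so on.
Hence $p_i$ contracts the whole chain.
Therefore $p_i(\Phi)=\{p_i(x)\}$.
As $x\in\Supp N_i$, this contradicts the third statement of the
lemma.
So $G=G_m$ is effective.

It remains to exclude a Mori fibration $f_m$.
Suppose that the chain ends with one, and let $\Psi$ be a general
fibre of $f_m\circ p_m$, of dimension $e\ge1$.
We recall why the manifold $\Psi$ is uniruled.
The class $\beta=-p_m^*D_m|_\Psi$ is the pull-back of an ample class
by the birational morphism $\Psi\to p_m(\Psi)$.
All $N_i$, and all $p_0$-exceptional divisors, are $p_m$-exceptional.
Hence $p_m^*D_m-K_W$ is the sum of an effective divisor, a nef class
and a $p_m$-exceptional divisor.
The last summand has zero intersection with $\beta^{e-1}$ on $\Psi$.
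Thus
$$
K_\Psi\cdot\beta^{e-1}\le-\beta^e<0 .
$$
So $K_\Psi$ is not pseudoeffective, and $\Psi$ is uniruled by
\cite{BDPP}, respectively by \cite{Ou}.

Take a rational curve $C\subset\Psi$ through a general point.
It is vertical, it is not contracted by $p_m$, and it does not lie
in $\Supp G$.
By \eqref{gap},
$$
p_0^*\Lambda\cdot C=p_m^*D_m\cdot C-G\cdot C<0,
$$
contrary to the hypothesis.
\end{proof}

\begin{warning}
The curves contracted by $f_i$ are negative on $D_i$, but their
lifts to $W$ need not be negative on $\Lambda$.
They may lie inside $\Supp G_i$, where the sign of $G_i\cdot C$ is
unknown.
For this reason the proof stops inside a step, at the time
$\theta$ when the difference $G_i-\theta N_i$ first vanishes along
a component of $N_i$.
\end{warning}

\begin{remark}
The choice of $\theta$ imitates the usual proof of (NEG).
Rational chain connectedness is used to prove that a fibre is
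contracted already in \cite{HM}.
Studying a nonprojective space through a minimal model program on
a resolution is the method of \cite{Sh97} and \cite{VP}.
Our program is run over $S$ and not over $X$, and its steps need
not correspond to any modification of $X$.
\end{remark}

The following examples show why one cannot argue with extremal
rays on $X$ itself.

\begin{example}\label{line}
(Koll\'ar; see \cite[Section~5.3]{Ko} and \cite{Bo95}.)
Let $Y$ be the blow-up of $\mathbb P^3$ along a smooth curve of type
$(3,k)$, $k\ge4$, on a smooth quadric.
Let $\ell_3$ and $\ell_k$ be the transforms of rulings that meet
the curve in $3$ and in $k$ points.
The transform of the quadric has degree $-1$ on $\ell_3$.
So it can be blown down along $\ell_3$ to a Moishezon manifold $X$
with Picard number $1$.
The class $K_X$ has degree $-6$ on the image of a general line,
and degree $2k-6>0$ on the image of $\ell_k$.
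Hence $\NE(X)$ is a whole line, and $0$ is the only nef class.

In dimensions $\ge4$ there are also Moishezon manifolds with
Picard group $\mathbb Z$ whose canonical bundle is big and not nef
\cite{Bo96}.
Again $\NE(X)$ is a line, and now $X$ is not even uniruled.
\end{example}

\begin{theorem}
Let $L$ be an adjoint class on $X$.
\begin{description}
\item{\rm (i)}
Under {\rm (ALG)} or {\rm (FUJ)}, if $L\cdot C\ge0$ for every
rational curve $C\subset X$, then $L$ is nef.
\item{\rm (ii)}
Under {\rm (ALG)}, let $A$ be a nef Cartier divisor on $X$.
If $L\cdot C\ge0$ for every rational curve $C\subset X$ with
$A\cdot C=0$, then $L+2nA$ is nef.
\end{description}
\end{theorem}

\begin{proof}
We prove both parts together, putting $A=0$ in (i).
Suppose that $L'=L+2nA$ is not nef.

\medskip
{\em Step 1. A model, and a linear form that is negative on $L'$.}
Take a model $\pi':Y'\to X$ as in the definition, for the class $L$.
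Then $\pi'^*L'$ is not nef.
So there are an ample class $h$ on $Y'$ and an irreducible compact
subvariety $V\subseteq Y'$ of dimension $d\ge1$, lying over a point
of $S$, with
$$
\pi'^*L'\cdot h^{d-1}\cdot V<0 .
$$
In (ALG) we can take a curve for $V$.
In (FUJ) we use the Demailly--P\u aun criterion: a class on a
compact K\"ahler manifold is nef if and only if all these numbers
are nonnegative \cite[Corollary~0.4]{DP}.

If $V\ne Y'$, blow up $V$.
Any proper birational morphism to $X$ is dominated by a finite
composition of blow-ups of $X$
\cite[5.7.12]{RG} \cite[Corollary~2]{Hi}.
After further blow-ups we obtain a smooth $Y$ and morphisms
$$
\nu:Y\to Y',\qquad \pi=\pi'\circ\nu:Y\to X,
$$
such that $\pi$ is a composition of blow-ups, $\nu$ is a log
resolution of the divisor in the definition, and $\nu$ factors
through the blow-up of $V$ when $V\ne Y'$.
Since $\pi$ is a composition of blow-ups, there is an effective
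Cartier divisor $E'$ on $Y$ with $-E'$ ample over $X$.
Then $-E'$ is ample over $Y'$ as well, and so $Y$ is a model.
Fix an ample class $H$ on $Y$.
Replacing $E'$ by a multiple, we can assume that
\begin{equation}\label{anti}
(H+E')\cdot C\le0\quad\text{for every curve $C$ contracted by $\pi$.}
\end{equation}

By construction there is a compact subvariety $F\subseteq Y$ with
$\nu(F)=V$ that is either a prime divisor or $Y$ itself.
For a class $\alpha$ on $Y$, put
$$
\gamma(\alpha)=\alpha\cdot(\nu^*h)^{d-1}\cdot H^{\dim F-d}\cdot F .
$$
By the projection formula, $\gamma(\pi^*L')$ is a positive multiple
of $\pi'^*L'\cdot h^{d-1}\cdot V$. Thus
\begin{equation}\label{neg}
\gamma(\pi^*L')<0 .
\end{equation}
The data $Y,H,E',F,\gamma$ are now fixed.

\medskip
{\em Step 2. The minimal model program.}
Write
$$
\pi^*L\equiv K_Y+\Gamma^+-E+M ,
$$
where $\Gamma^+$ has simple normal crossing support and
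coefficients in $[0,1]$, the divisor $E$ is effective and
$\pi$-exceptional, and $M$ is nef.
Let $\varepsilon>0$.
Choose $0<\delta<1$ so small that
$H_\varepsilon=\varepsilon H+\delta\Gamma^++M$ is ample, and put
$$
\Delta=(1-\delta)\Gamma^+,\qquad
D=K_Y+\Delta+H_\varepsilon+2n\pi^*A,\qquad
\Lambda=\pi^*L'+\varepsilon H .
$$
Then $D\equiv\Lambda+E$, and (MMP) applies to $D$.

We claim that the pull-back of $A$ has degree $0$ on every vertical
curve.
Only (ii) needs an argument.
Choose a Kawamata log terminal pair $(Y,\Delta')$ with
$K_Y+\Delta'\equiv K_Y+\Delta+H_\varepsilon$.
Assume inductively that $(Y_i,\Delta'_i)$ is Kawamata log terminal,
where $\Delta_i'$ is the transform of $\Delta'$, and that $Y_i$
carries a nef Cartier divisor $A_i$ with
$p_i^*A_i\sim p_0^*\pi^*A$.
Then $D_i\equiv K_{Y_i}+\Delta'_i+2nA_i$.
So the extremal ray contracted by $f_i$ is negative on
$K_{Y_i}+\Delta'_i$.
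By \cite{Ka} (see \cite[Theorem~3.8.1]{BCHM}) it is spanned by a
curve $R$ with $-(K_{Y_i}+\Delta'_i)\cdot R\le2n$.
Now $D_i\cdot R<0$ gives $A_i\cdot R<1$, that is, $A_i\cdot R=0$.
By the contraction theorem \cite[Theorem~3.25]{KM}, $A_i$ is
linearly equivalent to the pull-back of a nef Cartier divisor on
$Z_i$.
For $i<m$, let $A_{i+1}$ be the pull-back of that divisor to
$Y_{i+1}$.
The step is also a step of the program for $K_{Y_i}+\Delta'_i$,
so the induction continues.
Thus $p_0^*\pi^*A$ is pulled back from every $Z_i$, which proves
the claim.

The image in $X$ of a vertical rational curve $C\subset W$ is
therefore a point or a rational curve of $A$-degree $0$.
In both cases $p_0^*\Lambda\cdot C\ge0$.
Barrier now gives a nef class $P=p_m^*D_m$ on $W$ with
\begin{equation}\label{P}
P\equiv p_0^*(\pi^*L'+\varepsilon H)+G,\qquad 0\le G\le p_0^*E .
\end{equation}
Here $W$, $P$ and $G$ depend on $\varepsilon$.

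\medskip
{\em Step 3. The divisor $G$ is of size $\varepsilon$.}
Put $\Theta=\varepsilon p_0^*E'-G$.
For a curve $C\subset W$ contracted by $\pi\circ p_0$, formulas
\eqref{P} and \eqref{anti} give
$$
\Theta\cdot C=\varepsilon\,p_0^*(H+E')\cdot C-P\cdot C\le0 .
$$
The divisor $G$ is exceptional over $X$, because
$0\le G\le p_0^*E$.
So the push-forward of $\Theta$ to $X$ is
$\varepsilon\pi_*E'\ge0$.
By (NEG), $\Theta\ge0$.
Hence the divisor $G_Y=p_{0*}G$ satisfies
\begin{equation}\label{small}
0\le G_Y\le\varepsilon E' .
\end{equation}

\medskip
{\em Step 4. The limit.}
Let $F_W\subseteq W$ be the birational transform of $F$.
For a class $\alpha$ on $W$, put
$$
\gamma_W(\alpha)=\alpha\cdot(p_0^*\nu^*h)^{d-1}\cdot
(p_0^*H)^{\dim F-d}\cdot F_W .
$$
Then $\gamma_W\circ p_0^*=\gamma$.
The form $\gamma_W$ is nonnegative on nef classes, and on effective
divisors whose support does not contain $F_W$.

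By \eqref{P}, $G\cdot C=P\cdot C\ge0$ for the curves $C$ contracted
by $p_0$.
So the $p_0$-exceptional divisor $p_0^*G_Y-G$ is effective by (NEG).
Its support does not contain $F_W$, since $F$ has codimension
$\le1$ in $Y$.
Thus $\gamma_W(G)\le\gamma(G_Y)$, and
$$
0\le\gamma_W(P)\le
\gamma(\pi^*L')+\varepsilon\gamma(H)+\gamma(G_Y).
$$
By \eqref{small}, $\gamma(G_Y)\to0$ as $\varepsilon\to0$.
Hence $\gamma(\pi^*L')\ge0$, which contradicts \eqref{neg}.
\end{proof}

\begin{corollary}\label{mori}
Let $(X,B)$ be a log canonical pair under {\rm (ALG)} or {\rm (FUJ)}.
If $K_X+B$ is not nef, then there is a rational curve $C\subset X$
with $(K_X+B)\cdot C<0$.

In particular, a Moishezon manifold, or a compact manifold in
Fujiki's class $\mathcal C$, whose canonical bundle is not nef
contains a rational curve of negative canonical degree.
\end{corollary}

\begin{proof}
Apply part (i) of the theorem to the adjoint class $K_X+B$.
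\end{proof}

\begin{remark}
In the algebraic case the corollary extends to semi log canonical
pairs, by passing to the normalization.
It also extends to any base $S$ that is an algebraic space of finite
type over $\mathbb C$: replace $S$ by an affine \'etale
neighbourhood of the point under a negative curve, and work with a
component of the pull-back of $X$.
\end{remark}

\begin{corollary}[Cone theorem]\label{cone}
Under {\rm (ALG)}, let $L$ be an adjoint class, for instance
$K_X+B$ for a log canonical pair.
Then $\NE(X/S)$ is the closure of
$$
\NE(X/S)_{L\ge0}+\sum_C\R_{\ge0}[C],
$$
where $C$ runs over the rational curves with $L\cdot C<0$.
\end{corollary}

\begin{proof}
The space $N^1(X/S)$ embeds in $N^1(Y/S)$ for a model $Y$, so it is
finite-dimensional.
By duality it suffices to prove that a class $\alpha$ is nef if it
is nonnegative on the displayed cone.
Such an $\alpha$ is nonnegative on all rational curves.
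Being nonnegative on $\NE(X/S)_{L\ge0}$, it also lies in the closure
of the cone
$$
\mathcal K=\Nef(X/S)+\R_{\ge0}L .
$$
Choose $\eta$ in the relative interior of $\Nef(X/S)$.
We claim that $\alpha+\varepsilon\eta\in\mathcal K$ for all
$\varepsilon>0$.
If $L$ is not in the linear span of $\Nef(X/S)$, then $\mathcal K$
is closed, and the claim is clear.
If $L$ is in this span, then $\eta$ is in the relative interior of
$\mathcal K$, and the claim follows by convexity.

So $\alpha+\varepsilon\eta=M+tL$ with $M$ nef and $t\ge0$.
If $t=0$, this class is nef.
If $t>0$, it is a positive multiple of the adjoint class $L+M/t$,
and it is nonnegative on rational curves.
Then it is nef by the theorem.
Let $\varepsilon\to0$.
\end{proof}

By Example~\ref{line}, the cone in Corollary~\ref{cone} may have no
extremal rays at all.

\begin{corollary}
Under {\rm (ALG)} or {\rm (FUJ)}, let $(X,B)$ be a Kawamata log
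terminal pair with $-(K_X+B)$ nef, for example a manifold with
$K_X\equiv0$ and $B=0$.
Let $\alpha$ be a class whose pull-back to a model is big.
Then $\alpha$ is nef if and only if it is nonnegative on all
rational curves.
\end{corollary}

\begin{proof}
On a suitable model we have $\pi^*(K_X+B)\equiv K_Y+\Gamma$ with
$\Gamma$ the crepant boundary, and $\pi^*\alpha\equiv\Theta+M$ with
$\Theta\ge0$ and $M$ nef, where
$\Supp\Gamma\cup\Supp\Theta$ has simple normal crossings.
In (ALG) this follows from Kodaira's lemma.
In (FUJ) we resolve a K\"ahler current with analytic singularities
\cite[Section~3]{DP}.
The coefficients of $\Gamma$ are $<1$.
So, for small $t>0$, the formula
$$
\pi^*(t\alpha)\equiv K_Y+(\Gamma+t\Theta)+\bigl(tM-\pi^*(K_X+B)\bigr)
$$
shows that $t\alpha$ is adjoint, and the theorem applies.
\end{proof}

The theorem also removes the nefness hypothesis from the criterion
in (6).

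\begin{corollary}
Let $X$ be a compact manifold in Fujiki's class $\mathcal C$, and
let $M$ be a nef class on $X$.
If $K_X+M$ is big and has positive degree on every rational curve,
then it is a K\"ahler class.
In particular, a Moishezon manifold of general type whose canonical
bundle is positive on all rational curves is projective, with ample
canonical bundle.
\end{corollary}

\begin{proof}
The class $K_X+M$ is nef by the theorem.
By \cite[Theorem~1.7]{HX}, if the log canonical class of a
generalized Kawamata log terminal pair in Fujiki's class
$\mathcal C$ is nef, big and positive on rational curves, then it is
K\"ahler.
The last statement follows from the Kodaira embedding theorem.
\end{proof}

\begin{example}
The bound on the coefficients of $\Gamma$ cannot be dropped, even
for projective $X$.
Let $X$ be a ruled surface over an elliptic curve, with a section
$\Sigma$ such that $\Sigma^2=-1$, and with fibre $\ell$.
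Then $K_X+2\Sigma\equiv-\ell$.
This class has degree $0$ on the fibres, which are the only rational
curves, and degree $-1$ on $\Sigma$.
\end{example}

\begin{question}\label{qlen}
Can the curve in Corollary~\ref{mori} be chosen with
$-(K_X+B)\cdot C\le2n$, or with $-K_X\cdot C\le n+1$ when $X$ is
smooth and $B=0$?
Our argument gives no such bound, because it has no control of the
term $G'\cdot C$ in \eqref{signs}.
\end{question}

\begin{question}
Does Corollary~\ref{mori} hold for smooth proper varieties in
positive characteristic?
We use characteristic $0$ through resolution of singularities,
(MMP) and (RCC).
\end{question}

\subsection*{List of notation and terminology}

\noindent
adjoint class, a class $L$ with $\pi^*L\equiv K_Y+\Gamma+M$ as in
the definition

\medskip\noindent
(ALG), (FUJ), the algebraic setting and the setting of Fujiki's
class $\mathcal C$

\medskip\noindent
curve, an irreducible compact curve over a point of $S$; it is
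{\em rational\/} if its normalization is $\mathbb P^1$

\medskip\noindent
$D_i$, the transform of the class $D$ on $Y_i$

\medskip\noindent
$f_i:Y_i\to Z_i$, the extremal contraction of the $i$-th step, or
the final Mori fibration when $i=m$

\medskip\noindent
$G_i$, the divisor $p_0^*E-N_0-\dots-N_{i-1}$, which represents
$p_i^*D_i-p_0^*\Lambda$

\medskip\noindent
(MMP), (NEG), (RCC), the three quoted results: the minimal model
program, the negativity lemma, and rational chain connectedness of
fibres

\medskip\noindent
model, a resolution of $X$ that is projective over $S$, respectively
K\"ahler

\medskip\noindent
$n$, the dimension of $X$

\medskip\noindent
$N_i$, the $p_{i+1}$-exceptional divisor that represents
$p_i^*D_i-p_{i+1}^*D_{i+1}$

\medskip\noindent
$\NE(X/S)$, the closed cone generated by the classes of curves;
$\NE(X/S)_{L\ge0}$, its part on which $L\ge0$;
$\Nef(X/S)$, its dual cone

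\medskip\noindent
$p_i:W\to Y_i$, a common resolution of the varieties in (MMP)

\medskip\noindent
vertical curve, a curve on $W$ contracted by some $f_i\circ p_i$

\medskip\noindent
$\equiv$, equality of classes

\end{document}
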